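\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{exa}{Example}[section]
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}

\newcommand{\g}{\mathfrak g}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\hS}{\hat S}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\supp}{supp}

\title{Local limit theorems for stable-like random walks on nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We extend the local limit theorems of Gnedenko and Stone to simply connected nilpotent Lie groups and their lattices. If a random walk, rescaled by automorphisms or by suitable approximate automorphisms, converges in law to a full limit, then the limit has a continuous density and the local limit theorem holds, uniformly over two-sided translates. No symmetry, regularity, arithmetic or additional moment assumption is made. In particular, a finite second moment suffices for centered walks, and for all walks on stratified groups. For walks with drift on general nilpotent groups, we show that no moment of fixed order suffices.
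\end{abstract}

\section{Introduction}
The subject of this article is the passage from the large scale behavior of a random walk on a nilpotent group to its local behavior. Saloff-Coste and Zhang \cite{SZ} ask what it should mean for such a walk to be stable-like, and which properties of the step distribution govern its convolution powers. They find the order of magnitude of the return probability for several families of symmetric measures. In a vector space there is a definitive statement: attraction to a stable law already determines the exact local asymptotics. Our goal is to prove that statement on nilpotent groups.

\subsection{The abelian case in brief}
Let $S_n$ be a random walk on $\mathbb R^d$ such that $(S_n-b_n)/a_n$ converges in law to a non-degenerate limit. The limit is stable or Gaussian and has a density $p$. For lattice walks, the theorem of Gnedenko \cite{GK}, extended to $d>1$ by Rva\v ceva, says that $a_n^d\,\PP(S_n=x)$ is uniformly close, on the appropriate coset, to a constant multiple of $p((x-b_n)/a_n)$. Stone \cite{Stone} treated the non-lattice and mixed cases. Griffin, Jain and Pruitt \cite{GJP} and Griffin \cite{Griffin} obtained local estimates when convergence is weakened to stochastic compactness, and Griffin allowed $a_n$ to be a matrix. The strength of these results is that they assume nothing beyond the behavior of the rescaled walk in law.

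\subsection{Random walks on nilpotent groups}
Let $G$ be a simply connected nilpotent Lie group of step $s$, identified with its Lie algebra $\g$ by the exponential map. Fix a Euclidean norm $|\cdot|$ on $\g$; Lebesgue measure is a Haar measure. Set $\g_1=\g$ and $\g_{j+1}=[\g,\g_j]$. By Mal'cev's theorem, every finitely generated torsion-free nilpotent group is a lattice in such a group. Let $X_1,X_2,\dots$ be independent with law $\mu$, and let $S_n=X_1\cdots X_n$, with law $\mu^{(n)}$. A probability measure on $\g$ is \emph{full} if its projection to $\g/\g_2$ is not carried by an affine hyperplane.

Alexopoulos \cite{Alex1,Alex2} proved local limit theorems for centered measures which are finitely supported on a discrete group or have a compactly supported continuous density. General measures on the Heisenberg group were treated, under support or moment conditions, by Breuillard \cite{Br} and by Diaconis and Hough \cite{DH}. Hough \cite{Hough} treated centered non-lattice measures with enough moments on any $G$. The most general result of this kind is due to B\'enard and Breuillard \cite{BBllt}. It applies to measures whose projection to $\g/\g_2$ is non-lattice, allows a drift, and requires a moment of order greater than $d_\mu+2$, where $n^{-d_\mu/2}$ is the rate of decay. They leave open the lattice case, even for centered walks, and the uniformity of their estimate under arbitrary two-sided translations.

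For long jumps, the order of $\mu^{(2n)}(e)$ is computed for large families of symmetric measures on discrete groups in \cite{SCZ,CKSWZ1,SZ,SZ2}. Chen, Kumagai, Saloff-Coste, Wang and Zheng \cite{CKSWZ2} prove functional and local limit theorems for a class of such measures. They also record as unknown whether a full operator-stable process on a nilpotent group must have a density \cite[Section 1.2]{CKSWZ2}. For densities of stable semigroups on homogeneous groups, see \cite{Gl,GH}.

\subsection{New results}
We first describe where the walk lives. Let $L$ be the closed subgroup of $G\times\mathbb Z$ generated by $\Sigma=\supp(\mu)\times\{1\}$. Set
$$H_n=\{x\in G:(x,n)\in L\},\qquad H=H_0.$$
Then $S_n\in H_n=a^nH=Ha^n$ for any $a\in\supp(\mu)$. If $\mu$ is full, $G/H$ is compact (Lemma \ref{layers}). Let $m$ be the Haar measure on $H$ for which $G/H$ has volume $1$, and let $m_n$ be its left translate to $H_n$. In the non-lattice case, $H_n=G$ and $m_n$ is Lebesgue measure.

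A \emph{norming} is a sequence of pairs $(A_n,b_n)\in GL(\g)\times\g$. We set
$$W_n=A_n^{-1}(b_n^{-1}S_n),\qquad V(n)=|\det A_n|,$$
$$[x,y]_n=A_n^{-1}[A_nx,A_ny],\qquad \beta_ny=A_n^{-1}[b_n,A_ny].$$
We use three conditions. The first two concern the norming only.
\begin{description}
\item[($\mathcal B$)] Each $A_n$ preserves each $\g_j$, and the sequence $([\cdot,\cdot]_n,\beta_n)$ is bounded.
\item[($\mathcal N$)] The brackets do not collapse: every limit point $([\cdot,\cdot]_\infty,\beta_\infty)$ satisfies
$$[\g,\g_j]_\infty+\beta_\infty\g_j+\g_{j+2}=\g_{j+1},\qquad j\ge1.$$
\item[($\mathcal S$)] The sequence $(W_n)$ is tight and all its limit laws are full.
\end{description}
Condition ($\mathcal S$) is stochastic compactness. It is our notion of a stable-like walk, and it includes the Gaussian case. It forces $\mu$ to be full.

\begin{theo}\label{main}
Assume {\rm($\mathcal B$), ($\mathcal N$)} and {\rm($\mathcal S$)}. Let $n\to\infty$ along any sequence on which $W_n$ converges in law, say to $\nu$. Then $\nu$ has a continuous density $p$ vanishing at infinity and, for every $f\in C_c(G)$,
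\begin{equation}\label{LLT}
\Big|V(n)\,\E f(gS_nh)-\int_{H_n}f(gxh)\,p\big(A_n^{-1}(b_n^{-1}x)\big)\,dm_n(x)\Big|\longrightarrow0
\end{equation}
uniformly in $g,h\in G$.
\end{theo}

When $H$ is discrete, of covolume $c_H$, this reads
$$\sup_{x\in H_n}\big|V(n)\mu^{(n)}(x)-c_H\,p(A_n^{-1}(b_n^{-1}x))\big|\longrightarrow0 .$$
Conditions ($\mathcal B$) and ($\mathcal N$) are automatic if the $A_n$ are automorphisms and $b_n=e$. This is the classical definition of a domain of attraction on $G$ (see \cite{HS}), and we obtain the following statement at once.

\begin{cor}\label{auto}
Let $\mu$ be any probability measure on $G$. If there are automorphisms $A_n$ such that $A_n^{-1}S_n$ converges in law to a full measure, then the conclusions of Theorem \ref{main} hold with $b_n=e$. In particular, every full strictly stable law $\nu$ (that is, $\nu^{(n)}=A_n(\nu)$ for some automorphisms $A_n$) has a bounded continuous density.
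\end{cor}

Next, suppose that the projection of $\mu$ to $\g/\g_2$ has a mean, represented by $X\in\g$. Following \cite{BBclt}, set
$$\g^{(0)}=\g^{(1)}=\g,\qquad \g^{(i+1)}=[\g,\g^{(i)}]+[X,\g^{(i-1)}].$$
These ideals do not depend on the representative $X$, and $[\g^{(i)},\g^{(k)}]\subset\g^{(i+k)}$. Write $\g^{(i)}=\mathfrak m^{(i)}\oplus\g^{(i+1)}$ for $i\ge1$, with graded complements if $\g$ is stratified, and take $X\in\mathfrak m^{(1)}$. The \emph{diffusive norming} is given by $A_n=n^{i/2}$ on $\mathfrak m^{(i)}$ and $b_n=nX$. It has $V(n)=n^{d_\mu/2}$ with $d_\mu=\sum_{i\ge1}\dim\g^{(i)}$. We say that $\mu$ has a moment of order $r$ if $\int|x^{(i)}|^{r/i}d\mu<\infty$ for all $i$, where $x^{(i)}$ is the component in $\mathfrak m^{(i)}$. This holds if the left-invariant Riemannian distance to $e$ is in $L^r(\mu)$.

\begin{theo}\label{second}
Let $\mu$ be full, and use the diffusive norming.
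\begin{enumerate}
\item If $\mu$ has a second moment, and if $X=0$ or $G$ is stratified, then \eqref{LLT} holds as $n\to\infty$, uniformly in $g,h$.
\item If $\mu$ has moments of all orders then, for any $G$ and $X$, \eqref{LLT} holds with $h=e$, uniformly in $g$.
\end{enumerate}
\end{theo}

Both parts include the lattice case. The restriction in the first part cannot be removed.

\begin{theo}\label{counter}
With the diffusive norming, there are examples of the following two kinds. In both, $H=G$ and $U$ is a compact subset of $G$.
\begin{enumerate}
\item A group of dimension $11$ and a compactly supported measure such that
$$\limsup_{n}\ V(n)\sup_{g,h}\PP(gS_nh\in U)=\infty.$$
\item For each $r\ge2$, a group and a measure with a moment of order $r$ such that
$$\limsup_{n}\ V(n)\sup_{g}\PP(gS_n\in U)=\infty.$$
\end{enumerate}
\end{theo}

Thus the two-sided uniformity asked about in \cite{BBllt} holds for centered walks and on stratified groups, and fails in general. Moreover, the order of the moment assumed in the uniform theorem of \cite{BBllt} has to depend on the group.

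\begin{rem}
Theorem \ref{counter} shows that ($\mathcal N$) cannot be dropped from Theorem \ref{main}. This condition excludes those multi-strength measures of \cite{SCZ,CKSWZ2,SZ} whose jumps in some commutator direction are larger than what commutators produce. We do not treat these, nor groups which are only virtually nilpotent, and we obtain no rate of convergence.
\end{rem}

The proof takes a Fourier transform in one central layer at a time. Commutators of long pieces of the walk bound the convolution operator attached to each central character. The use of commutators to obtain such a gap goes back to Guivarc'h \cite{Gu}, and norm estimates in unitary representations are the basis of \cite{Br}. Layer by layer spectral bounds are also used for finite nilpotent groups; see, e.g., \cite{HHS}. We pass from one layer to the next by the inequality $|PF|\le P|F|$, known in mathematical physics as the diamagnetic inequality. This step requires no moments and is insensitive to translations.

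\section{Commutator inequalities}
In this section and the next, ($\mathcal B$), ($\mathcal N$) and ($\mathcal S$) are in force. Unless otherwise stated, constants depend only on $G$, $\mu$ and the norming.

\subsection{The space-time walk}
Let $\g_0=\g\oplus\mathbb R$ be the Lie algebra of $G\times\mathbb R$, identify $G$ with $G\times\{0\}$, and set $\hS_k=(S_k,k)\in L$. Define
$$\hat A_n(x,t)=(A_nx+tb_n,\,nt),\qquad \|u\|_n=|\hat A_n^{-1}u|,\qquad u\cdot_nv=\hat A_n^{-1}(\hat A_nu\;\hat A_nv).$$
The bracket of $(x,t)$ and $(y,t')$ for the law $\cdot_n$ is $([x,y]_n+t\beta_ny-t'\beta_nx,\,0)$. By ($\mathcal B$) and the Campbell--Hausdorff formula, the laws $\cdot_n$ are polynomials of degree at most $s$ with bounded coefficients. So, uniformly in $n$, a product of a fixed number of elements of bounded (or small) $n$-norm has bounded (or small) $n$-norm. We use this without further comment. Since $\hat A_n^{-1}\hS_n=(0,1)\cdot_n(W_n,0)$, the variables $\|\hS_n\|_n$ are tight.

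The following lemma is a form of the root compactness of nilpotent groups (see \cite{HS}) which is uniform in the group law.

\begin{lem}\label{tight}
\begin{enumerate}
\item The family $\{\|\hS_k\|_n:n\ge1,\ k\le2n\}$ is tight.
\item $\|\hS_k\|_n\to0$ in probability as $k/n\to0$.
\item $\|A_n^{-1}\|\to0$.
\end{enumerate}
\end{lem}

\begin{proof}
1. It suffices to consider $k\le n$. Given $\eta<1/3$, choose $R$ such that $B=\{\|u\|_n\le R\}$ satisfies $\PP(\hS_n\in B)\ge1-\eta$ for all $n$. Conditioning on the last $n-k$ steps, we find $c_k$ with $\PP(\hS_k\in Bc_k)\ge1-\eta$, and we may take $c_0=c_n=e$. If $k+l\le n$, the sets $Bc_kBc_l$ and $Bc_{k+l}$ intersect, so $c_{k+l}\in BBc_kBc_l$.

We show by induction on $j\ge0$ that $c_k=d_kz_k$, where $z_k\in\g_j$, $z_0=z_n=0$, and $\|d_k\|_n$ is bounded in terms of $R$ and $j$. For $j=0$, take $z_k=c_k$. Assume the claim for $j$. As $\g_j$ is central modulo $\g_{j+1}$, we get
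$$\|z_{k+l}-z_k-z_l\|\le C,\qquad k+l\le n,$$
in the norm induced by $\|\cdot\|_n$ on $\g_j/\g_{j+1}$. Let $M=\|z_k\|$ be maximal and let $l=\min(k,n-k)$. Then $\|z_l\|\ge M-C$, and hence $M\ge\|z_{2l}\|\ge2M-3C$. Thus $M\le3C$, which gives the claim for $j+1$. The case $j=s+1$ bounds $c_k$.

2. Consider a sequence with $k/n\to0$ along which $\cdot_n$ converges to a law $\cdot_\infty$ and $\hat A_n^{-1}\hS_k$ converges in law to $Y$. By part 1, the products $Y_1\cdot_\infty\ldots\cdot_\infty Y_r$ of independent copies of $Y$ form a tight family in $r$. If $Y\in\g_j$ almost surely, these products are sums modulo $\g_{j+1}$. A non-zero random walk in a vector space is not tight, so $Y\in\g_{j+1}$ almost surely. Hence $Y=0$.

3. By part 2, every subsequence has a further subsequence along which $\|\hS_1\|_n\to0$ almost surely. The set of $u$ with $\|u\|_n\to0$ along it is a subalgebra of $\g_0$ containing $\Sigma$. Since $\mu$ is full, $\Sigma$ spans $\g_0/\g_2$, so this subalgebra is $\g_0$.
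\end{proof}

\subsection{Central layers and random commutators}
Set $L_1=H$, and let $L_{j+1}$ be the closure of the commutator subgroup $[L,L_j]$. These are normal subgroups of $L$ with $L_j\subset\g_j$. Define
$$Q_j=L/L_{j+1},\qquad Z_j=L_j/L_{j+1},\qquad \mathfrak a_j=\g_j/\g_{j+1}.$$
Then $Q_0=\mathbb Z$ and $Q_s=L$. For $1\le j\le s$, $Z_j$ is central in $Q_j$ and $Q_j/Z_j=Q_{j-1}$. Let $\iota_j:Z_j\to\mathfrak a_j$ be the natural map. For $\xi\in\mathfrak a_j^*$, let $\chi_\xi=e^{i\xi\circ\iota_j}$, an element of the dual group $\widehat Z_j$.

Define words by $w_1=x_0^{-1}x_1$ and $w_{j+1}=x_{j+1}w_jx_{j+1}^{-1}w_j^{-1}$. If $x_0,\dots,x_j\in L$ have the same time coordinate, then $w_j\in L_j$ and
\begin{equation}\label{word}
w_j(x_0,\dots,x_j)\equiv\ad(x_j)\cdots\ad(x_2)(x_1-x_0)\pmod{\g_{j+1}}.
\end{equation}
The next lemma uses only that $\mu$ is full.

\begin{lem}\label{layers}
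The set $w_j(\Sigma^{j+1})$ generates a dense subgroup of $Z_j$, and $L_j$ is cocompact in $\g_j$. The map $\iota_j$ is proper, and $\xi\mapsto\chi_\xi$ is an open homomorphism with discrete kernel.
\end{lem}

\begin{proof}
Words in $\Sigma$ with time coordinate $0$ are dense in $H$. In the abelian group $Q_1$, they are products of values of $w_1$. The commutator induces a continuous bimultiplicative map $L\times Z_j\to Z_{j+1}$ whose image generates a dense subgroup. The first assertion follows by induction.

By \eqref{word} and fullness, $\iota_j(Z_j)$ spans $\mathfrak a_j$, so it is cocompact. By downward induction, $\g_j=L_jC_j$ with $C_j$ compact. If $x\in L_j$ has image in a given compact subset of $\mathfrak a_j$, then $x\in\g_{j+1}C=L_{j+1}C_{j+1}C$ for a fixed compact set $C$. Hence $\iota_j$ is proper. Its kernel is therefore compact, and the annihilator of this kernel is an open subgroup of $\widehat Z_j$. This annihilator is the dual of the closed cocompact subgroup $\iota_j(Z_j)$ of $\mathfrak a_j$, that is, the quotient of $\mathfrak a_j^*$ by a discrete subgroup.
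\end{proof}

In the non-lattice case, $\iota_1$ has dense closed image. Then all the $\iota_j$ are onto and $H=G$, as stated in the introduction.

Fix $j$. Let $T_k\in L_j$ be the value of $w_j$ on $j+1$ independent copies of $\hS_k$. For $\xi\in\mathfrak a_j^*$, set $\|\xi\|_n=\sup\{|\xi(x)|:x\in\g_j,\ \|x\|_n\le1\}$. Let $D_j(n)$ be the absolute value of the determinant of $A_n$ on $\mathfrak a_j$. The unit ball of $\|\cdot\|_n$ in $\mathfrak a_j^*$ has volume proportional to $1/D_j(n)$.

\begin{lem}\label{spread}
There are positive constants $c_0,n_0,C,\kappa$ such that, for all $\xi\in\mathfrak a_j^*$ and $n\ge k\ge n_0$,
\begin{gather}
\PP\big(c_0\|\xi\|_k\le|\xi(T_k)|\le\|\xi\|_k/c_0\big)\ge c_0,\label{nondeg}\\
C^{-1}\|\xi\|_k\le\|\xi\|_n\le C(n/k)^\kappa\|\xi\|_k.\label{doubling}
\end{gather}
\end{lem}

\begin{proof}
We have $S_k\equiv b_k+A_kW_k$ modulo $\g_2$. So \eqref{word} gives
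$$A_k^{-1}T_k\equiv(\beta_k+[W_k^j,\cdot\,]_k)\cdots(\beta_k+[W_k^2,\cdot\,]_k)(W_k^1-W_k^0)\pmod{\g_{j+1}},$$
where the $W_k^i$ are independent copies of $W_k$. Suppose \eqref{nondeg} fails for $c_0=1/l$ at some $k_l\ge l$ and $\xi_l$, for every $l$. Normalize $\|\xi_l\|_{k_l}=1$. Along a subsequence, the brackets, the maps $\beta_{k_l}$ and the laws of $W_{k_l}$ converge, and $\xi_l\circ A_{k_l}\to\zeta\ne0$. Then
$$\zeta\big((\beta_\infty+[x_j,\cdot\,]_\infty)\cdots(\beta_\infty+[x_2,\cdot\,]_\infty)(x_1-x_0)\big)=0$$
for all $x_0,\dots,x_j$ in the support of the limit law. The left side depends only on the classes of the $x_i$ in $\g/\g_2$ and is affine in each. By fullness it vanishes identically. By ($\mathcal N$) and induction, the vectors appearing in it span $\mathfrak a_j$. This contradicts $\zeta\neq0$.

By Lemma \ref{tight}, there is $C$ such that $\PP(|\xi(T_n)|>C\|\xi\|_k)<c_0$ whenever $n\le2k$. Comparing with \eqref{nondeg} at time $n$, we get $\|\xi\|_n\le(C/c_0)\|\xi\|_k$ for $n_0\le n\le2k$. Both inequalities in \eqref{doubling} follow.
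\end{proof}

By \eqref{doubling}, $D_j(n)$ grows at most polynomially, and $D_j(\lfloor\theta n\rfloor)\asymp D_j(n)$ for large $n$ and fixed $\theta>0$.

\subsection{Norms of convolution operators}
The following theorem plays the role of the classical bound on a characteristic function. Set $\Omega_n(R)=\{\chi_\xi:\|\xi\|_n<R\}$.

\begin{theo}\label{gap}
There are Borel functions $\omega_n$ on $\widehat Z_j$ and a bounded function $\gamma$ on $[0,\infty)$, tending to $0$ at infinity, with the following properties.
\begin{itemize}
\item If $\pi$ is a unitary representation of $Q_j$ in which $Z_j$ acts by the character $\chi$, then $\|\E\pi(\hS_n)\|\le\omega_n(\chi)$.
\item For every compact $K\subset\widehat Z_j$ and every $R\ge0$,
$$\limsup_{n}\ D_j(n)\int_{K\setminus\Omega_n(R)}\omega_n(\chi)^2\,d\chi\le\gamma(R).$$
\end{itemize}
\end{theo}

\begin{proof}
Set $\mathcal E_k(\chi)=\E|\chi(T_k)-1|^2\le4$, and let $\ell$ be the length of the word $w_j$. Take a unit vector $v$ and put $v_i=\E\pi(\hS_{ik})v$. For $0\le i<2\ell$,
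$$\E\|\pi(\hS_k)v_i-v_{i+1}\|^2=\E\|\pi(\hS_k)^{-1}v_{i+1}-v_i\|^2=\|v_i\|^2-\|v_{i+1}\|^2\le1-\|v_{2\ell}\|^2 .$$
Apply the letters of $T_k$ to $v_\ell$ one at a time. After a letter with exponent $\pm1$ has been applied to $v_i$, replace the result by $v_{i\pm1}$. The index stays in $[0,2\ell]$, and it returns to $\ell$ because the exponents sum to zero. By Minkowski's inequality,
$$\mathcal E_k(\chi)\|v_\ell\|^2=\E\|\pi(T_k)v_\ell-v_\ell\|^2\le\ell^2(1-\|v_{2\ell}\|^2).$$
Since $\|v_{2\ell}\|\le\|v_\ell\|$, this gives $\|\E\pi(\hS_{2\ell k})\|^2\le(1+\mathcal E_k(\chi)/\ell^2)^{-1}$. Taking powers, the first property holds with
$$\omega_n(\chi)=C\inf_{k\ge1}\exp\big(-c\,n\,\mathcal E_k(\chi)/k\big).$$

Let $O$ be an open ball around $0$ in $\mathfrak a_j^*$ on which $\xi\mapsto\chi_\xi$ is injective and $\|\xi\|_{n_0}\le c_0$. Let $\xi\in O$ and $n\ge n_0$, and suppose $\|\xi\|_n>c_0$. Take the largest $k<n$ with $\|\xi\|_k\le c_0$. By \eqref{doubling}, $\|\xi\|_k\ge c$ and $n/k\ge c\|\xi\|_n^{1/\kappa}$. By \eqref{nondeg}, $\mathcal E_k(\chi_\xi)\ge c_0^3\|\xi\|_k^2/4$. Therefore
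$$\omega_n(\chi_\xi)\le C\exp(-c\|\xi\|_n^{1/\kappa}),\qquad\xi\in O,$$
the case $\|\xi\|_n\le c_0$ being trivial. By Lemma \ref{layers}, the image of $O$ is open, and $d\chi$ is a multiple of $d\xi$ on it. Its contribution is thus at most
$$\gamma(R)=C\int_{|\zeta|\ge R}\exp(-c|\zeta|^{1/\kappa})\,d\zeta.$$
By the same lemma, the continuous function $\mathcal E_1$ vanishes only at the trivial character. So $\omega_n$ is exponentially small on the rest of $K$, while $D_j(n)$ grows at most polynomially.
\end{proof}

\section{The local limit theorem}
Choose Haar measures on the groups $Q_j$ and $Z_j$ such that the one on $L$ extends $m$, and such that
$$I\phi(xZ_j)=\int_{Z_j}\phi(xz)\,dz$$
maps functions on $Q_j$ to functions on $Q_{j-1}$ with the same integral. All these groups are nilpotent, hence unimodular. On each $Q_j$, write $\lambda(y)\phi(x)=\phi(y^{-1}x)$ and $\lambda(\sigma)=\int\lambda(y)\,d\sigma(y)$, and set $P=\E\lambda(\hS_1)$. Then $P^k=\E\lambda(\hS_k)$, and $I$ commutes with left translations. Let $V_j=D_1\cdots D_j$, so that $V_0=1$ and $V_s=V$. For $f\in C_c^+(Q_j)$, set
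$$N_n(f)=\sup_{h\in Q_j}\|P^n\lambda(h)f\|_2 .$$
This is non-increasing in $n$. Also $\|P^n\lambda(\sigma)f\|_2\le\|\sigma\|N_n(f)$ for every finite signed measure $\sigma$.

\subsection{The upper bound}
\begin{theo}\label{upper}
There is a constant $C$ such that, for $0\le j\le s$, $f\in C_c^+(Q_j)$ and $F\in C_c^+(L)$,
\begin{gather}
\limsup_n\ V_j(n)^{1/2}N_n(f)\le C\|f\|_1,\label{L2}\\
\limsup_n\ V(n)\sup_{g,h\in L}\E F(g\hS_nh)\le C\|F\|_1.\label{Linf}
\end{gather}
\end{theo}

We begin with two tools, for $j\ge1$. The first restricts the central frequencies to a compact set. Let $f\in C_c^+(Q_j)$ and $0<\eta\le1/2$. Choose a compact symmetric neighborhood $U$ of $e$ in $Z_j$ such that the function $f_\eta(x)=\sup_{z\in U}|f(zx)-f(x)|$ satisfies $\|f_\eta\|_1\le\eta\|f\|_1$. Choose a probability density $q$ on $Z_j$ with $\int_Uq\ge1-\eta$ whose Fourier transform has compact support $K$. (Take $q=|v|^2$, where $v$ is a unit vector of $L^2(Z_j)$ which has compactly supported Fourier transform and is close to a unit vector supported in $U$.) Splitting the integral $\lambda(q)$ over $U$ and its complement gives
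\begin{equation}\label{approx}
f\le2\lambda(q)(f+f_\eta),\qquad |f-\lambda(q)f|\le f_\eta+\lambda(\rho)f,
\end{equation}
where $\rho=q\mathbf 1_{U^c}\,dz+\eta\delta_e$ has mass at most $2\eta$. Since $Z_j$ is central, $\lambda(q)$ commutes with all translations.

The second tool is the step from $Q_j$ to $Q_{j-1}$. Let $\phi=\lambda(\sigma)f'$, where $f'\in C_c^+(Q_j)$ and $\sigma$ is a finite signed measure. Set $\phi_\chi(x)=\int_{Z_j}\phi(xz)\chi(z)\,dz$. Then $|\phi_\chi|$ is a function on $Q_{j-1}$, and $|\phi_\chi|\le I|\phi|$.

\begin{lem}\label{descent}
For every integer $t\ge1$,
$$\|P^{2t}\lambda(q)\phi\|_2^2\le\int_K\omega_t(\chi)^2\,\big\|P^t|\phi_\chi|\big\|_{L^2(Q_{j-1})}^2\,d\chi .$$
\end{lem}

\begin{proof}
Let $\mathcal H_\chi$ be the Hilbert space of functions $F$ on $Q_j$ with $F(z^{-1}x)=\chi(z)F(x)$ for $z\in Z_j$ and $|F|\in L^2(Q_{j-1})$. Left translation is a unitary representation on $\mathcal H_\chi$ in which $Z_j$ acts by $\chi$. The map $\phi\mapsto\phi_\chi\in\mathcal H_\chi$ commutes with left translations. By Plancherel's theorem on each coset of $Z_j$, the left side equals $\int|\hat q(\chi)|^2\|P^{2t}\phi_\chi\|^2d\chi$. Now $|\hat q|\le\mathbf 1_K$, and $\|P^{2t}\phi_\chi\|\le\omega_t(\chi)\|P^t\phi_\chi\|$ by Theorem \ref{gap}. Finally, $|P^t\phi_\chi|\le P^t|\phi_\chi|$.
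\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
For $j=0$, \eqref{L2} is clear. For $j\ge1$, take $\eta=1/2$ and $t=\lfloor n/2\rfloor$. By \eqref{approx} and Lemma \ref{descent} with $\phi=\lambda(h)(f+f_\eta)$,
$$N_n(f)^2\le4\,N_t\big(I(f+f_\eta)\big)^2\int_K\omega_t^2\,d\chi.$$
As $V_j(n)\le CV_{j-1}(t)D_j(t)$, Theorem \ref{gap} with $R=0$ gives \eqref{L2} by induction.

The same proof gives \eqref{L2} for the adjoint $P^*$, which is also an average of left translations and whose powers have the same norms on $\mathcal H_\chi$.

Given $F$, choose $f_2\in C_c^+(L)$ with $\|f_2\|_1\le2\|F\|_1$ such that $f_2(xy)\ge F(x)$ for all $x$ and all $y$ in a neighborhood of $e$. Let $f_1\in C_c^+(L)$ be a probability density supported in that neighborhood. Then $F(x)\le\langle\lambda(x)f_1,f_2\rangle$, and so
$$\E F(g\hS_nh)\le\|P^t\lambda(h)f_1\|_2\,\|(P^*)^t\lambda(g^{-1})f_2\|_2 .$$
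This proves \eqref{Linf}.
\end{proof}

\subsection{Averaging at intermediate scales}
We now show that the walk forgets how its initial mass was distributed inside a set of small $n$-diameter. Let $f\in C_c^+(Q_j)$ be supported in $H/L_{j+1}$. Let $\mathcal M_n(f,\epsilon)$ be the set of pairs $(\sigma_1,\sigma_2)$ of probability measures on $H/L_{j+1}$ such that, for some $y\in G$, the function $\lambda(\sigma_1+\sigma_2)f$ vanishes outside $\{x:\|xy\|_n\le\epsilon\}$. Here $xy$ is read in $\g_0/\g_{j+1}$, with the quotient norm.

\begin{theo}\label{forget}
For all $\theta\in(0,1]$ and $\eta>0$, there is $\epsilon>0$ such that, for every $f$ as above,
$$\limsup_n\ V_j(n)^{1/2}\sup_{\mathcal M_n(f,\epsilon)}\big\|P^{\lfloor\theta n\rfloor}\lambda(\sigma_1-\sigma_2)f\big\|_2\le\eta\|f\|_1 .$$
\end{theo}

\begin{proof}
We use induction on $j$. If $j=0$, then $\sigma_1=\sigma_2$. Let $j\ge1$ and $\eta\le1/2$. It suffices to obtain the bound $C\eta\|f\|_1$, where $C$ may depend on $\theta$.

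Set $t=\lfloor\theta n/3\rfloor$. Choose $R$ with $\gamma(R)\le\eta^2$. By \eqref{doubling}, there is $R'$ such that $\|\xi\|_t<R$ implies $\|\xi\|_n\le R'$ for large $n$. By Lemma \ref{tight}, we can choose $0<\delta\le\theta/3$ and $\epsilon>0$ such that, with $k=\lfloor\delta n\rfloor$, the variable
$$\Delta=\min\Big\{2,\ R'\sup_{\|w\|_n\le\epsilon}\|\hS_kw\|_n\Big\}$$
satisfies $\E\Delta\le\eta$ for large $n$. Decrease $\epsilon$ so that the theorem holds at level $j-1$ for the pair $(\delta,\eta)$. None of these choices depends on $f$.

Take $q$ and $K$ as in \eqref{approx}. Set $\phi=\lambda(\sigma_1-\sigma_2)f$, $\phi^+=\lambda(\sigma_1+\sigma_2)f$ and $u=P^k\phi$. By \eqref{approx},
$$\|P^{\lfloor\theta n\rfloor}(\phi-\lambda(q)\phi)\|_2\le2N_t(f_\eta)+4\eta N_t(f),$$
which has the required size by \eqref{L2}. By Lemma \ref{descent},
\begin{equation}\label{split}
\|P^{\lfloor\theta n\rfloor}\lambda(q)\phi\|_2^2\le\int_K\omega_t(\chi)^2\big\|P^t|u_\chi|\big\|_2^2\,d\chi .
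\end{equation}
For every $\chi$ we have $|u_\chi|\le P^kI\phi^+$, so $\|P^t|u_\chi|\|_2\le2N_t(If)$. By Theorem \ref{gap} and \eqref{L2}, the set $K\setminus\Omega_t(R)$ contributes at most $C\eta^2\|f\|_1^2/V_j(n)$ to \eqref{split} for large $n$.

Now let $\chi=\chi_\xi$ with $\|\xi\|_t<R$. Extend $\xi$ to a linear form on $\g_0/\g_{j+1}$ of $n$-norm at most $R'$, and set $\Psi(x)=e^{i\xi(xy)}$ for $x\in Q_j$. By centrality, $\Psi(xz)=\Psi(x)\chi(z)$ for $z\in Z_j$. Hence
$$|u_\chi|=|I(\Psi u)|\le|Iu|+I(|\Psi-1|\,|u|).$$
If $\lambda(\hS_k)\phi^+(x)\ne0$, then $xy=\hS_kw$ with $\|w\|_n\le\epsilon$, and so $|\Psi(x)-1|\le\Delta$. Therefore
$$|u_\chi|\le|P^kI\phi|+\E\big[\Delta\,\lambda(\hS_k)I\phi^+\big].$$
The last term is of the form $\lambda(\sigma)If$, where $\sigma$ is a positive measure of mass $2\E\Delta\le2\eta$. Thus
$$\big\|P^t|u_\chi|\big\|_2\le\|P^kI\phi\|_2+2\eta N_t(If).$$
The projections of $\sigma_1,\sigma_2$ to $Q_{j-1}$ form a pair in $\mathcal M_n(If,\epsilon)$. By the induction hypothesis and \eqref{L2}, the right side is at most $C\eta\|f\|_1V_{j-1}(n)^{-1/2}$ for large $n$. Since $\int_K\omega_t^2\le C/D_j(n)$ for large $n$, the set $\Omega_t(R)$ also contributes at most $C\eta^2\|f\|_1^2/V_j(n)$ to \eqref{split}.
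\end{proof}

\subsection{Proof of Theorem \ref{main}}
Write $\mathcal D_n(f,g,h;p)$ for the difference inside the absolute value in \eqref{LLT}. We may pass to subsequences freely, so assume that $\cdot_n$ converges to a nilpotent group law $\cdot_\infty$. The identity component of $H$ is open in $H$ and is a subalgebra $\mathfrak h$ of $\g$. Call a sequence $h_n\in H$ \emph{tame} if the restrictions of $A_n^{-1}\Ad(h_n)$ to $\mathfrak h$ are bounded. In Steps 1--3 we take $F\in C_c^+(H)$, $g_n\in H_{-n}$ and $h_n\in H$.

\medskip\noindent\emph{Step 1: tame sequences.}
Let $\varphi_\epsilon$ be a continuous probability density on $\g$ supported in $\{|w|\le\epsilon\}$. Set
$$p_\epsilon(w)=\int\varphi_\epsilon(v^{-1}\cdot_\infty w)\,d\nu(v).$$
This is a continuous probability density vanishing at infinity, and $p_\epsilon\,dw\to\nu$ weakly as $\epsilon\to0$. We claim that
\begin{equation}\label{tame}
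\limsup_n|\mathcal D_n(F,g_n,h_n;p_\epsilon)|\le\eta(\epsilon)\|F\|_1
\end{equation}
for tame $(h_n)$, where $\eta(\epsilon)\to0$ as $\epsilon\to0$, independently of $F$, $(g_n)$ and $(h_n)$.

Let $\tau_n$ be the probability measure on $H$ proportional to $\varphi_\epsilon(A_n^{-1}y)\,dm(y)$. Its normalizing constant is asymptotic to $V(n)$. Indeed, for $\varphi\in C_c(\g)$,
$$V(n)\int\varphi=\int_{G/H}\int_H\varphi(A_n^{-1}c\cdot_nA_n^{-1}y)\,dm(y)\,d(cH),$$
where $c$ can be kept in a compact set, so that $A_n^{-1}c\to0$ uniformly. It suffices to apply this to $\varphi_\epsilon\pm\delta\varphi_0$, where $\varphi_0\in C_c^+(\g)$ equals $1$ near $\supp\varphi_\epsilon$, and to let $\delta\to0$.

Next, $\E\varphi_\epsilon(W_n^{-1}\cdot_nw)\to p_\epsilon(w)$ uniformly in $w$. This follows from convergence in law on compact sets, and from tightness at infinity. Substituting $x=S_ny$, we get for every $F'\in C_c(H)$
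\begin{multline}\label{smoothed}
V(n)\int\E F'(g_nS_nyh_n)\,d\tau_n(y)\\
=\int_{H_n}F'(g_nxh_n)\,p_\epsilon\big(A_n^{-1}(b_n^{-1}x)\big)\,dm_n(x)+o(1).
\end{multline}

By tameness, there is a compact neighborhood $U$ of $e$ in $H$ on which $\|h_nxh_n^{-1}\|_n\le\epsilon$ for all $n$. Let $f_1$ be a continuous probability density supported in $U$, and take $F'(x)=\langle\lambda(x)f_1,F\rangle$. Put $\sigma_1=\delta_{h_n}$ and $\sigma_2=\tau_n*\delta_{h_n}$. For small $\epsilon$, this pair belongs to $\mathcal M_n(f_1,3\epsilon)$, with $y=h_n^{-1}$. The difference between $V(n)\E F'(g_nS_nh_n)$ and the left side of \eqref{smoothed} is
$$V(n)\Big\langle P^{\lfloor n/2\rfloor}\lambda(\sigma_1-\sigma_2)f_1,\ (P^*)^{\lceil n/2\rceil}\lambda\big((g_n^{-1},n)\big)F\Big\rangle .$$
By Theorem \ref{forget} and \eqref{L2} for $P^*$, its absolute value has upper limit at most $\eta(\epsilon)\|F\|_1$. This is \eqref{tame} with $F'$ in place of $F$ on the left. Finally, $|F-F'|\le\sup_{y\in U}|F(\cdot\,y)-F|$, a function in $C_c^+(H)$ whose integral tends to $0$ as $U$ shrinks. So \eqref{tame} follows from \eqref{Linf} and the boundedness of $p_\epsilon$.

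\medskip\noindent\emph{Step 2: the density.}
The sequence $h_n=e$ is tame. Given $w\in\g$, cocompactness provides a bounded sequence $c_n\in G$ with $x_n=b_n(A_nw)c_n\in H_n$. Take $g_n=x_n^{-1}$. By Lemma \ref{tight}, the integral term in $\mathcal D_n(F,g_n,e;p_\epsilon)$ tends to $p_\epsilon(w)\|F\|_1$. The other term does not depend on $\epsilon$, so \eqref{tame} gives
$$|p_\epsilon(w)-p_{\epsilon'}(w)|\le\eta(\epsilon)+\eta(\epsilon').$$
Hence $p_\epsilon$ converges uniformly to a continuous function $p$ vanishing at infinity, which is the density of $\nu$. Letting $\epsilon\to0$ in \eqref{tame}, we get $\mathcal D_n(F,g_n,h_n;p)\to0$ for tame $(h_n)$.

\medskip\noindent\emph{Step 3: the other sequences.}
Suppose that the norm of $A_n^{-1}\Ad(h_n)$ on $\mathfrak h$ tends to infinity. We show that both terms of $\mathcal D_n$ tend to $0$. The support of $F$ meets finitely many cosets of $\mathfrak h$. Splitting $F$ and changing $g_n$, we may assume that $F\le\mathbf 1_U$ with $U\subset\mathfrak h$ compact. There are unit linear forms $\ell_n$ on $\mathfrak h$ with
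$$|\ell_n(v)|\le o(1)\,\|h_nvh_n^{-1}\|_n\quad\text{for all }v\in\mathfrak h,$$
given by top singular vectors. We may assume that $\ell_n\to\ell$.

Fix $R$ and let $B_n=\{x\in H_n:g_nxh_n\in U,\ \|b_n^{-1}x\|_n\le R\}$. If $x,x_n\in B_n$, then $v=h_n^{-1}x_n^{-1}xh_n$ lies in $U^{-1}U$ and $\|h_nvh_n^{-1}\|_n$ is bounded. So $\ell(v)=o(1)$, uniformly. The compact set $U^{-1}U\cap\ker\ell$ is $m$-null. Choose $F_0\in C_c^+(H)$ equal to $1$ near this set, with $\|F_0\|_1$ as small as we wish. For large $n$, either $B_n$ is empty or
$$\mathbf 1_{B_n}(x)\le F_0(h_n^{-1}x_n^{-1}xh_n),\qquad x\in H_n .$$
Hence $m_n(B_n)\to0$ and, by \eqref{Linf}, $V(n)\PP(S_n\in B_n)\to0$.

The rest of the integral term is at most $\|F\|_1\sup_{|w|>R}p(w)$. For the rest of the other term, let $t=\lfloor n/2\rfloor$. If $|W_n|>R$, then one of the independent halves $\hS_t$ and $\hS_t^{-1}\hS_n$ has $n$-norm greater than some $R_1$, where $R_1\to\infty$ with $R$. Condition on this half and apply \eqref{Linf} to the other one. For large $n$ we obtain
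\begin{equation}\label{tail}
V(n)\,\E\big[F(g_nS_nh_n);\,|W_n|>R\big]\le C\|F\|_1\max_{k\le n}\PP(\|\hS_k\|_n>R_1).
\end{equation}
By Lemma \ref{tight}, both remainders are small when $R$ is large.

\medskip\noindent\emph{Step 4: arbitrary translations.}
Let $f\in C_c(G)$ and $g_n,h_n\in G$. By cocompactness, $g_n=c_ng_n'$ and $h_n=h_n'c_n'$, with $g_n'\in H_{-n}$, $h_n'\in H$ and $c_n,c_n'$ bounded. Along a subsequence, the functions $x\mapsto f(c_nxc_n')$ on $H$ converge uniformly, with supports in a fixed compact set, to some $F\in C_c(H)$. By \eqref{Linf} and the boundedness of $p$,
$$\mathcal D_n(f,g_n,h_n;p)=\mathcal D_n(F,g_n',h_n';p)+o(1).$$
Along a further subsequence, Step 2 or Step 3 applies to the positive and negative parts of $F$. This proves Theorem \ref{main}.\qed

\section{Applications and variations}

\subsection{Long jump walks}
Condition ($\mathcal S$) can be checked by a classical limit theorem in the vector space $\g$. Set $W_n'=A_n^{-1}(X_1+\dots+X_n-b_n)$.

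\begin{lem}\label{transfer}
Along any sequence on which $[\cdot,\cdot]_n$, $\beta_n$ and the law of $W_n'$ converge, the law of $W_n$ converges. Hence, under {\rm($\mathcal B$)}, if $(W_n')$ is tight with full limit laws, then {\rm($\mathcal S$)} holds.
\end{lem}

\begin{proof}
We use Feinsilver's theorem \cite{Fe}, in the form given in \cite[Theorem 2.1]{Ch}. Let $\rho_n$ be probability measures on a Lie group, and let $y_i$ be smooth compactly supported functions which are exponential coordinates near $e$. Suppose that $n\rho_n(y_i)$ and $n\rho_n(y_iy_l)$ converge, and that there is a L\'evy measure $\Pi$ with $n\rho_n(F)\to\Pi(F)$ for all bounded continuous $F$ vanishing near $e$. Then $\rho_n^{(n)}$ converges weakly. This also applies along a subsequence, since the missing terms can be taken from the limiting semigroup. In a vector space, these conditions are necessary as well \cite[Chapter 15]{Ka}.

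The vectors $\hat A_n^{-1}(X_i,1)$, $i\le n$, are i.i.d.\ with sum $(W_n',1)$. So their laws satisfy these conditions in the vector space $\g_0$. They still do so when $\g_0$ is viewed as the first layer of the free nilpotent group $\mathbb F$ of step $s$ over $\g_0$. Hence their products in $\mathbb F$ converge in law. The canonical homomorphisms $\mathbb F\to(\g_0,\cdot_n)$ are convergent linear maps, and they send these products to $(0,1)\cdot_n(W_n,0)$. For the last assertion, note that $W_n\equiv W_n'$ modulo $\g_2$.
\end{proof}

Write $\g_j=\mathfrak m_j\oplus\g_{j+1}$, let $\delta_r=r^j$ on $\mathfrak m_j$, and put $|x|_*=\max_j|x_j|^{1/j}$, where $x_j\in\mathfrak m_j$ are the components of $x$. On a lattice of $G$, $1+|x|_*$ is comparable to one plus the word length, and the degree of volume growth is $d=\sum j\dim\mathfrak m_j$ \cite{Gu}. The norming $A_n=\delta_{n^{1/\alpha}}$, $b_n=e$ satisfies ($\mathcal B$) and ($\mathcal N$), because $[\cdot,\cdot]_n$ tends to the associated graded bracket.

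\begin{cor}\label{stable}
Let $0<\alpha<2$, and let $\mu$ be symmetric with $\mu(|x|_*>r)\le Cr^{-\alpha}$. Suppose that, as $r\to\infty$, no vague limit point of $r^\alpha\delta_{1/r}(\mu)$ on $\g\setminus\{0\}$ is carried by a hyperplane containing $\g_2$. Then Theorem \ref{main} applies, with $V(n)=n^{d/\alpha}$. If the limit point is unique, then $W_n$ converges, $p(0)>0$, and
$$(2n)^{d/\alpha}\,\E f(S_{2n})\longrightarrow p(0)\int_Hf\,dm,\qquad f\in C_c(G).$$
\end{cor}

\begin{proof}
The tail bound prevents escape of mass to infinity and gives
$$n\,\E\big[|A_n^{-1}X_1|^2;\ |A_n^{-1}X_1|_*\le\epsilon\big]\le C\epsilon^{2-\alpha},\qquad\epsilon\le1.$$
Truncated means vanish by symmetry. So the limit laws of $W_n'$ are symmetric infinitely divisible laws, without Gaussian part, whose L\'evy measures are among the vague limit points. They are full, and Lemma \ref{transfer} applies. By symmetry, $H_{2n}=H$.

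To see that $p(0)>0$, take a non-zero $f\in C_c^+(G)$ and let $F(x)=\int_Gf(y)f(xy)\,dy$. Then $\E F(S_{2n})=\|\mu^{(n)}*f\|_{L^2(G)}^2$. Half of the mass of $\mu^{(n)}*f$ lies in a set of volume $CV(n)$. By the Cauchy--Schwarz inequality, $\E F(S_{2n})\ge c/V(n)$.
\end{proof}

\begin{exa}
Let $S=(s_1,\dots,s_k)$ be any tuple in $G$ whose projection spans $\g/\g_2$. Let $\psi$ be a positive probability on $\mathbb Z^k$ with $\psi(\bar a)\sim c\|\bar a\|^{-k-\alpha}$. The coordinate-wise measure $\nu_{\psi,S}$ of \cite{SZ} is the symmetrized image of $\psi$ under $\pi_S(\bar a)=s_1^{a_1}\cdots s_k^{a_k}$. The maps $\delta_{1/r}\pi_S(r\bar a)$ converge locally uniformly on $\mathbb R^k$ to a polynomial map equal to $\sum a_is_i$ modulo $\g_2$, and $|\pi_S(\bar a)|_*\le C\|\bar a\|$ on $\mathbb Z^k$. So Corollary \ref{stable} applies with a unique limit point, whether or not $\langle S\rangle$ is discrete. Here $H_n=H$ for all $n$. If $\langle S\rangle$ is discrete, $n^{d/\alpha}\nu_{\psi,S}^{(n)}(e)$ therefore tends to a positive constant.

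The first assertion of the corollary also covers the measures on a lattice that have a finite weak $\alpha$-moment and satisfy condition ($\mathcal L_\alpha$) of \cite{SZ}. For these, each vague limit point dominates a non-zero absolutely continuous measure.
\end{exa}

\subsection{Diffusive walks}
\begin{proof}[Proof of Theorem \ref{second}]
For the diffusive norming, $[\cdot,\cdot]_n$ and $\beta_n$ converge. If $x\in\mathfrak m^{(i)}$ and $y\in\mathfrak m^{(k)}$, the limits are $[x,y]_\infty=[x,y]^{(i+k)}$ and $\beta_\infty y=[X,y]^{(k+2)}$. The variables $W_n'$ converge in law to a full limit: use the central limit theorem on $\mathfrak m^{(1)}$, the law of large numbers on $\mathfrak m^{(2)}$, and Marcinkiewicz's law on the other components. By Lemma \ref{transfer}, $W_n$ converges to a full limit. This is the central limit theorem of \cite{BBclt}.

1. Condition ($\mathcal B$) holds in both cases, and ($\mathcal N$) is clear if $X=0$. Let $\g=\mathfrak v_1\oplus\dots\oplus\mathfrak v_s$ be stratified, so that $\mathfrak m^{(1)}=\mathfrak v_1$. By the recursion defining $\g^{(i)}$, we have $\mathfrak m^{(2)}=[\mathfrak v_1,\mathfrak v_1]_\infty$ and
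$$\mathfrak m^{(i)}=[\mathfrak v_1,\mathfrak m^{(i-1)}]_\infty+\beta_\infty\mathfrak m^{(i-2)},\qquad i\ge3.$$
Thus $\g_2=[\mathfrak v_1,\g]_\infty+\beta_\infty\g$. Both operations send $\mathfrak v_j$ into $\mathfrak v_{j+1}$, so ($\mathcal N$) holds. Apply Theorem \ref{main}.

2. Let $\tilde G$ be the free nilpotent group of step $s$ over $\mathfrak m^{(1)}$, and let $\varpi:\tilde G\to G$ be the canonical map, with kernel $K$. Lift each $X_i$ by a linear section, and multiply it by an independent variable uniformly distributed in the unit ball of $K$. Tildes refer to the lifted walk. Its step distribution is full, has all moments, and has the same mean $X$. Also $\tilde H\supset K$, so $\tilde H_n=\varpi^{-1}(H_n)$. Part 1 applies to this walk.

We need a bound on moments. Every non-constant monomial in the coordinates of the rescaled step $(\tilde A_n^{-1}(\tilde X_1-X),1/n)$ has expectation $O(1/n)$. Give the coordinates their degrees in the stratification, and give time degree $1$. The rescaled transition operator preserves the finite-dimensional space of polynomials of weighted degree at most any given bound, and acts on it as $\mathrm{Id}+O(1/n)$. So all moments of $\|(\tilde S_k,k)\|_n$ are bounded for $k\le n$.

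Let $\tilde f\in C_c(\tilde G)$ and $y\in\tilde G$. If $\tilde f(y^{-1}\tilde S_n)\neq0$, then one of the two halves of the space-time walk has $n$-norm at least $c\|b_n^{-1}y\|_n^{1/s}-C$. As in \eqref{tail}, for every $A$ and large $n$,
$$\tilde V(n)\,\E|\tilde f(y^{-1}\tilde S_n)|\le C_{A,\tilde f}\,(1+\|b_n^{-1}y\|_n)^{-A}.$$
By part 1, $\tilde p$ is then rapidly decreasing too. Using part 1 again,
\begin{equation}\label{lift}
|\tilde{\mathcal D}_n(\tilde f,y^{-1},e;\tilde p)|\le\Phi_n\big(\tilde A_n^{-1}(b_n^{-1}y)\big),
\end{equation}
where $\Phi_n(w)=\min\{\epsilon_n,C(1+|w|)^{-A}\}$, $\epsilon_n\to0$ and $A>\dim\tilde G$.

Since $\varpi(\tilde\g^{(i)})=\g^{(i)}$, the linear maps $\varpi_n=A_n^{-1}\varpi\tilde A_n$ converge to a surjection $\varpi_\infty$. Moreover $W_n=\varpi_n\tilde W_n$. Let $\varpi_{n*}\Phi$ denote the density of the image of $\Phi(w)\,dw$ under $\varpi_n$. With compatible Haar measures,
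$$\frac{V(n)}{\tilde V(n)}\int_K\Phi\big(\tilde A_n^{-1}(xk)\big)\,dk=(\varpi_{n*}\Phi)(A_n^{-1}\varpi x).$$
Given $f\in C_c(G)$, choose $\tilde f$ with $\int_K\tilde f(kx)\,dk=f(\varpi x)$. Integrate \eqref{lift} over $y\in\varpi^{-1}(g^{-1})$ and multiply by $V(n)/\tilde V(n)$. This gives
$$|\mathcal D_n(f,g,e;\varpi_{n*}\tilde p)|\le\sup\varpi_{n*}\Phi_n\longrightarrow0 .$$
As $\tilde p$ is continuous and rapidly decreasing, $\varpi_{n*}\tilde p$ converges uniformly to $\varpi_{\infty*}\tilde p=p$.
\end{proof}

\subsection{Collapsing brackets}
\begin{proof}[Proof of Theorem \ref{counter}]
\emph{The group.} Let $\mathcal P$ be the space of polynomials on $\mathbb R^3$ with basis
$$1,\quad x,\quad y,\quad z,\quad y^2,\quad xy,\quad yz,\quad x^2+y^2z .$$
It is invariant under translations. For $N\ge1$, let $\mathbb R^3$ act on $E=\mathrm{Hom}(\mathcal P,\mathbb R^N)$ by $(u\omega)(\varphi)=\omega(\varphi(u+\cdot))$. Let $G=\mathbb R^3\ltimes E$, with product $(u,\omega)(u',\omega')=(u+u',\omega+u\omega')$. This is a simply connected nilpotent group of dimension $3+8N$. Its abelianization map is $(u,\omega)\mapsto(u,\omega(1))$.

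\emph{The measure.} Set $n_l=2^{l!}$ and $\theta=\sum_{l\ge2}n_l^{-5}$. Let $\zeta$ take each of the values $\pm2^{-l}$, $l\ge2$, with probability $1/n_l$, and be $0$ otherwise. For part 1, take $N=1$ and $J=0$. For part 2, take $N>20(r+1)$, and let $J$ take each of the values $\pm n_l^{10}$, $l\ge2$, with probability $n_l^{-10(r+1)}$, and be $0$ otherwise. Let $B$ be a Bernoulli variable of mean $\theta$. A step of the walk is
$$\Big(\big(1+\zeta_1,\ \theta(1+\zeta_1)+\zeta_2-B,\ \zeta_3+J\big),\ \ \varphi\mapsto\varphi(0)\,\eta\Big).$$
Here $\zeta_1,\zeta_2,\zeta_3$ and the $N$ coordinates of $\eta$ are copies of $\zeta$, and all variables are independent. This measure is non-lattice, so $H=G$. It has compact support in part 1 and a moment of order $r$ in part 2. Its mean is $X=(1,0,0)$.

For $v\in\mathbb R^N$, the element $\varphi\mapsto\partial_x^a\partial_y^b\partial_z^c\varphi(0)\,v$ of $E$ lies in $\g^{(1+2a+b+c)}$. The derivatives corresponding to $1,x,y,z,y^2,xy,yz,x^2$ form a basis of $\mathcal P^*$. Their weights $1+2a+b+c$ add up to $23$. Hence
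\begin{equation}\label{23}
V(n)\ge n^{(3+23N)/2}.
\end{equation}

\emph{A large atom.} We have $S_n=\big(R_n,\ \varphi\mapsto\sum_{t\le n}\varphi(R_{t-1})\eta_t\big)$, where $R_t=(x_t,y_t,z_t)$ is a walk in $\mathbb R^3$. Take $n=n_i$ with $i$ large, and set
$$\epsilon=\sum_{l\ge i}n_l^{-5},\qquad M=n^{10},\qquad q=n_{i-1}^5=n^{o(1)},\qquad k_t=y_t-\epsilon x_t .$$
Then $\theta-\epsilon\in q^{-1}\mathbb Z$, and both $\epsilon$ and $|1-M\epsilon^2|$ are $O(n^{-5})$. Let $Y$ be the random vector consisting of $x_n-n$, $k_n$, $z_n$ and the eight sums $\sum_{t\le n}\varphi(x_{t-1},k_{t-1},z_{t-1})\eta_t$, for
\begin{equation}\label{monomials}
\varphi\in\{1,\ x,\ k,\ z,\ k^2,\ xk,\ kz,\ k^2z\}.
\end{equation}
By orthogonality of its terms, the sum attached to $x^ak^bz^c$ has second moment $O(n^{1+2a+b+c})$. These eight exponents add up to $22$. The first three entries of $Y$ have second moments $O(n)$.

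With probability tending to $1$, we have $\max_{t\le n}|R_t|\le3n$, and all copies of $\zeta$ used up to time $n$ lie in $2^{-i}\mathbb Z\subset q^{-1}\mathbb Z$. In that case, the coordinates of $Y$ lie in $q^{-6}\mathbb Z$. By Chebyshev's inequality and counting, there is a value $Y_0$ such that the event $\Lambda=\{Y=Y_0,\ \max_{t\le n}|R_t|\le3n\}$ satisfies
$$\PP(\Lambda)\ge n^{-(3+22N)/2-o(1)} .$$

\emph{Conjugation.} Let $h=((0,0,-M),0)$. Then
$$hS_nh^{-1}=\Big(R_n,\ \varphi\mapsto\sum_{t\le n}\varphi(x_{t-1},\,k_{t-1}+\epsilon x_{t-1},\,z_{t-1}-M)\,\eta_t\Big).$$
For each basis element $\varphi$ of $\mathcal P$, the polynomial $\varphi(x,k+\epsilon x,z-M)$ is a linear combination of the monomials \eqref{monomials} plus an error. The error is zero for $1,x,y,z$. For the other four basis elements it is, respectively,
$$\epsilon^2x^2,\qquad\epsilon x^2,\qquad\epsilon xz,\qquad(1-M\epsilon^2)x^2+2\epsilon xkz+\epsilon^2x^2z .$$
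On $\Lambda$, these errors contribute $O(n\cdot n^3\cdot n^{-5})$ to the sums. So on $\Lambda$, the vector $R_n$ is determined exactly, and the $E$-component of $hS_nh^{-1}$ is determined up to $o(1)$. Thus $hS_nh^{-1}\in Ug$ on $\Lambda$, where $U$ is the unit ball of $E$ and $g\in G$ is not random. By \eqref{23},
$$V(n)\,\PP(hS_nh^{-1}\in Ug)\ge n^{N/2-o(1)} .$$
This proves part 1.

For part 2, let $h_0=((1,\theta,0),0)$. The first step equals $h_0h$ with probability at least $cn^{-10(r+1)}$. Applying the last estimate to the next $n$ steps,
$$V(n+1)\,\PP(S_{n+1}\in h_0Ugh)\ge n^{N/2-10(r+1)-o(1)}\longrightarrow\infty .$$
The image of $\mu$ under inversion has the same $V(n)$ and the same moments. It has the property stated in part 2, with the compact set $(h_0U)^{-1}$.
\end{proof}

\end{document}
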